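# Maximal growth of Sobolev norms for Schrödinger equations with smooth bounded potentials on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain proved that on the flat torus the Sobolev norms of solutions of $i\partial_tu=(-\Delta+V(t,x))u$ grow more slowly than any power of $t$, provided all derivatives of $V$ are bounded. We show that this fails for a suitable metric on every closed manifold of dimension at least three, and for metrics on $\mathbb T^d$, $d\ge3$, arbitrarily close to the flat one. In our examples the $H^s$ norms grow exactly like $t^{s/2}$, the largest possible rate. On a four-dimensional nilmanifold we obtain the same rate, and absolutely continuous Floquet spectrum, with a time-periodic potential.

## 1. Introduction

Let $(M,g)$ be a closed Riemannian manifold. Let $\mathcal B$ be the Fréchet space of real smooth functions on $\mathbb R\times M$ that are bounded together with all their derivatives. For $V\in\mathcal B$ consider
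$$i\partial_tu=(-\Delta_g+V(t,\cdot))u,\qquad u(0)=u_0,\tag{1}$$
and write $\mathcal U(t,t')$ for its unitary propagator.

There is a universal upper bound,
$$\|u(t)\|_{H^s}\le C_s(1+|t|)^{s/2}\|u_0\|_{H^s},\qquad s\ge0.\tag{2}$$
To see this, let $P(t)=-\Delta_g+V(t)+1+\sup|V|$. Then $P^Nu$ solves (1) with source $i(\partial_tP^N)u$, and $\partial_tP^N$ has order $2N-2$. Hence $\|u(t)\|_{H^{2N}}\lesssim\|u_0\|_{H^{2N}}+|\int_0^t\|u\|_{H^{2N-2}}|$. Induction and interpolation give (2). See [16] for abstract bounds of this type.

### Previous results

Bourgain [6] showed that on $\mathbb T^d$ the exponent $s/2$ can be replaced by any $\epsilon>0$. This was extended to Zoll manifolds and certain surfaces of revolution [8, 16, 2], and to all flat tori [4]. The most general result is that of Bambusi and Langella [3]. It covers steep globally integrable systems, including compact simply connected Lie groups. These works leave a basic question open:

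> Does the $t^\epsilon$ bound hold on every closed manifold? If not, what is the optimal universal exponent?

To my knowledge, no power lower bound was known for any closed manifold and any $V\in\mathcal B$. The examples of Bourgain [5, 6] and Chabert [7] grow logarithmically. Power growth is known for perturbations of operators with asymptotically constant spectral gaps, such as the harmonic oscillator [9, 1, 15, 18]. It is also known on tori for random potentials without uniform bounds on all derivatives (see [11]).

For time-periodic perturbations, absolutely continuous Floquet spectrum occurs for the harmonic oscillator [10] and is excluded under growing-gap hypotheses [13].

### New results

**Theorem 1.** Let $M$ be a closed manifold of dimension $d\ge3$. There is a smooth metric $g$ on $M$ with the following properties.

**(a)** Every neighbourhood of $0$ in $\mathcal B$ contains a potential $V$ for which there is a unit vector $u_*\in L^2(M)$ such that, for every $s>0$ and every $u_0\in H^s$ with $\langle u_0,u_*\rangle\neq0$,
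$$c\,t^{s/2}\le\|u(t)\|_{H^s}\le C\,t^{s/2}\qquad(t\ge1).\tag{3}$$
Here $c,C>0$ do not depend on $t$.

**(b)** Given a positive function $G(t)=o(t)$, one can instead choose $V\in\mathcal B$ tending to $0$ with all derivatives as $t\to\infty$. The lower bound then becomes $c\,G(t)^{s/2}$ for large $t$.

The metric can be chosen to agree with any given metric outside any given ball. If $M=\mathbb T^d$, it can alternatively be chosen arbitrarily $C^\infty$-close to the standard flat metric.

Thus (2) is optimal in every dimension $d\ge3$, and Bourgain's theorem is unstable under smooth perturbations of the metric. The case of surfaces is not settled here.

**Theorem 2.** There are a closed real-analytic Riemannian four-manifold and a smooth real potential $V_0$, $2\pi$-periodic in time, such that the following hold for $V=FV_0$ and every $F>0$.

- The monodromy $\mathcal U(2\pi,0)$ has an infinite-dimensional reducing subspace on which its spectrum is absolutely continuous.
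- Estimate (3) holds for every $u_0\in H^s$, $s>0$, that is not orthogonal to this subspace.

### Method

The starting point is the idea used by Haus and Maspero [12] for semiclassical anharmonic oscillators. Following Levi and Zehnder [14], they tailor the force to one classical orbit so that it feeds energy into that orbit. They then transfer the growth to the quantum system with a wave packet. Their force must weaken as the orbit speeds up, which gives logarithmic growth. Their packet may spread, which limits the time.

We remove both limitations by choosing the geometry. Our packet runs fast in a direction $z$, but drifts with bounded speed in a direction $y$. A smooth potential can therefore follow it in $y$ and push with a force that does not weaken. The energy is exactly affine in the $y$-momentum, so the packet does not spread in $y$.

The push moves the packet in a third direction $x$, where there is only finite room. We therefore run a cycle: we push the packet out in an excited transverse state and bring it back in the ground state. Cycle $k$ takes time of order $k$, raises the $z$-frequency from $k$ to $k+1$, and makes a summable error.

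The pushing resembles surfatron acceleration (Katsouleas–Dawson). The cycle resembles Mather's acceleration mechanism and Turaev's adiabatic cycles [19]. The tools are adiabatic expansions (compare [17]), second-order averaging, Agmon estimates and Cook's method.

We write $D=-i\partial$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure. Unmarked norms are $L^2$ norms. We fix a real $\rho\in C^\infty(\mathbb T)$ with $\rho(\eta)=\eta$ for $|\eta|\le2$. We also fix a smooth $\vartheta:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$.

## 2. Wave packets that do not spread

For $\kappa>0$ and $\mu>1/2$, the Morse operator
$$h_{\mu,\kappa}=D_x^2+(\mu-\kappa e^x)^2\quad\text{on }L^2(\mathbb R)$$
has essential spectrum $[\mu^2,\infty)$. Below it, the spectrum consists of the simple eigenvalues [20, §23]
$$\lambda_n(\mu)=(2n+1)\mu-(n+\tfrac12)^2,\qquad 0\le n<\mu-\tfrac12.\tag{4}$$

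We treat two families of operators together, for large $\mu$.

- **(M)** $K(\mu)=h_{\mu,\kappa}-\lambda_n(\mu)$ with $n$ fixed, $\varepsilon=\mu^{-1/2}$ and $x_\mu=\log(\mu/\kappa)$. Changing $\kappa$ only translates $x$, so estimates are uniform in $\kappa$.
- **(E)** $K(\mu)=D_x^2+(x^2-\mu)^2-2x$, with $\varepsilon=\mu^{-1/4}$ and $x_\mu=\sqrt\mu$.

In both cases $K(\mu+\nu)=K(\mu)+\nu K'(\mu)+\nu^2$. In the variable $\sigma=(x-x_\mu)/\varepsilon$, the operator $\varepsilon^2K$ equals, respectively,
$$D_\sigma^2+\varepsilon^{-2}(e^{\varepsilon\sigma}-1)^2-(2n+1)+\varepsilon^2(n+\tfrac12)^2,$$
$$D_\sigma^2+(2\sigma+\varepsilon^3\sigma^2)^2-2-2\varepsilon^3\sigma .$$
Its value $K_0$ at $\varepsilon=0$ is a shifted harmonic oscillator with one-dimensional kernel. The frequency is $\varpi=1$ in case (M) and $\varpi=2$ in case (E).

Let $\mathcal H_n$ be the normalized Hermite functions. In case (M) we have $\|K(\varepsilon^{-1/2}\mathcal H_n(\sigma))\|=O(\varepsilon^{-1})$, and $0$ is the only point of the spectrum of $K$ in $(-\varepsilon^{-2},\varepsilon^{-2})$. So, with the appropriate sign, the real normalized eigenfunction satisfies
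$$f_n(\mu,\kappa;x)=\varepsilon^{-1/2}\mathcal H_n(\sigma)+O_{L^2}(\varepsilon).\tag{5}$$

### Formal correctors

Let $\mathcal S^l$ be the space of formal series $\sum_{i\ge l}\varepsilon^{i-1/2}P_i(\sigma)e^{-\varpi\sigma^2/2}$ with real polynomials $P_i$. The $L^2(dx)$ pairing of two such series is a formal series in $\varepsilon$. At fixed $x$,
$$\partial_\mu\varepsilon=-\tfrac12\varepsilon^3,\quad\partial_\mu\sigma=-\varepsilon+\tfrac12\varepsilon^2\sigma\qquad\text{in case (M)},$$
$$\partial_\mu\varepsilon=-\tfrac14\varepsilon^5,\quad\partial_\mu\sigma=-\tfrac12\varepsilon+\tfrac14\varepsilon^4\sigma\qquad\text{in case (E)}.$$
Hence $\partial_\mu$, $K'$ and $K$ map $\mathcal S^l$ into $\mathcal S^{l+1}$, $\mathcal S^{l-1}$ and $\mathcal S^{l-2}$, respectively.

There is $\phi\in\mathcal S^0$ with $\langle\phi,\phi\rangle=1$ and $K\phi=0$. In case (E), expand and normalize the exact solution $e^{\mu x-x^3/3}$, which is a multiple of $e^{-\sigma^2-\varepsilon^3\sigma^3/3}$. In case (M), Rayleigh–Schrödinger perturbation theory gives a formal eigenvector with eigenvalue $O(\varepsilon^{-1})$. Its truncations are quasimodes of arbitrarily high order. By (4), the formal eigenvalue therefore vanishes, and $\phi$ is the asymptotic expansion of $f_n$.

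If $f\in\mathcal S^l$ and $\langle f,\phi\rangle=0$, then $f\in K\mathcal S^{l+2}$. Indeed, the leading term of $f$ is orthogonal to $\ker K_0$, so one can solve at leading order in the Hermite basis. The remainder is still orthogonal to $\phi$ because $K$ is symmetric, and one iterates.

Since $\langle\partial_\mu\phi,\phi\rangle=0$, we obtain $\phi_1\in\mathcal S^3$ and $\phi_2\in\mathcal S^6$ with
$$K\phi=0,\qquad K\phi_1=\partial_\mu\phi,\qquad K\phi_2=\partial_\mu\phi_1-c(\mu)\phi.\tag{6}$$
Here $c=\langle\partial_\mu\phi_1,\phi\rangle=O(\varepsilon^4)$, and $\partial_\mu^jc=O(\varepsilon^6)$ for $j\ge1$.

Now truncate $\phi,\phi_1,\phi_2,c$ at order $20$, keeping the notation. Then (6) holds up to $O(\varepsilon^{10})$ in $L^2$, also after any fixed number of $\mu$-derivatives. This is because the Taylor remainders of the coefficients grow at most exponentially in $\sigma$ and are multiplied by a Gaussian. In case (M) we also have $\|\phi-f_n\|=O(\varepsilon^{10})$.

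**Lemma 3.** Fix $\alpha>0$ and $a\in C_c^\infty(-1,1)$. Let $\mu(t)$ be smooth and large, with $|\dot\mu|\le C_0$. Let $\theta$ be real with $\dot\theta=-\dot\mu^2c(\mu(t))$, and put
$$\Phi(t,\nu,x)=e^{i\theta(t)}\big(\phi+i\dot\mu\phi_1-\dot\mu^2\phi_2\big)(\mu(t)+\nu,x),\qquad\Phi_j=\tfrac1{j!}\partial_\nu^j\Phi|_{\nu=0},$$
$$U(t,x,\eta)=\sum_{j=0}^7\Phi_j(t,x)\,(\alpha D_\eta)^ja(\eta).$$
Then $U$ is supported in $|\eta|<1$, $\|U-e^{i\theta}\phi\,a\|=O(\varepsilon)$, and
$$\big\|\big(i\partial_t-K(\mu(t)+\alpha D_\eta)\big)U\big\|\lesssim\varepsilon^6+|\ddot\mu|\varepsilon^3.\tag{7}$$
On $\{|x-x_{\mu(t)}|\ge r\}$, for any fixed $r>0$, both $U$ and $\partial_xU$ are $O(\varepsilon^\infty)$ in $L^2$.

*Proof.* By (6), up to the truncation errors,
$$\begin{aligned}e^{-i\theta}(i\partial_t-K(\mu+\nu))\Phi={}&\dot\mu^2\big(c(\mu)-c(\mu+\nu)\big)\phi+\dot\mu^2c(\mu)(i\dot\mu\phi_1-\dot\mu^2\phi_2)\\&-\ddot\mu(\phi_1+2i\dot\mu\phi_2)-i\dot\mu^3\partial_\mu\phi_2.\end{aligned}$$
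Each Taylor coefficient of this residual at $\nu=0$ is $O(\varepsilon^6+|\ddot\mu|\varepsilon^3)$.

Apply $i\partial_t-K-\nu K'-\nu^2$ to $\sum_{j\le7}\nu^j\Phi_j$. The result is the degree-seven Taylor polynomial of the residual, minus
$$\nu^8(K'\Phi_7+\Phi_6)+\nu^9\Phi_7.$$
These last coefficients are $O(\varepsilon^6)$, since $\|\Phi_j\|\lesssim\varepsilon^j$ and $\|K'\Phi_j\|\lesssim\varepsilon^{j-1}$. Substituting $\alpha D_\eta$ for $\nu$ and applying the result to $a$ gives (7). The other claims follow from the formula for $U$ and its Gaussian factor. ∎

## 3. The three-dimensional model

Fix $\alpha,\beta>0$ and $\alpha'\in\mathbb R$. Constants below may depend on them. On $\mathbb R_x\times\mathbb T^2_{y,z}$ put
$$H_0=D_x^2+(Y-e^xZ)^2+Z^2,\qquad Y=\alpha D_y+\alpha'D_z,\quad Z=\beta D_z.$$
Let $g_0$ be the metric for which $\partial_x$, $i(Y-e^xZ)$ and $iZ$ are orthonormal. Its volume density is constant and these fields are divergence free. Hence $H_0=-\Delta_{g_0}$.

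For integers $m$ and $k>0$ let $\mu(m,k)=\alpha m+\alpha'k$. On functions $f(x)e^{i(my+kz)}$, the operator $H_0$ acts as $h_{\mu(m,k),\beta k}+\beta^2k^2$. Its eigenfunctions and eigenvalues there are
$$e_n(m,k)=f_n(\mu(m,k),\beta k;x)\,e^{i(my+kz)},\qquad E_n(m,k)=\beta^2k^2+\lambda_n(\mu(m,k)).$$

Fix $a\in C_c^\infty(-1,1)$, viewed on $\mathbb T$, with Fourier coefficients $a_j$ satisfying $\sum|a_j|^2=1$. From now on $k$ is a large integer that labels the cycle. Let $W=W_k$ be the least integer $\ge\log k$ such that
$$\sum_{|j|>W}|j|^8|a_j|\le k^{-2}.\tag{8}$$
Then $W_k$ is nondecreasing and $W_k=k^{o(1)}$. We write $X\lessapprox X'$ if $X\le C_\epsilon k^\epsilon X'$ for every $\epsilon>0$.

A **packet of type $(n,m,k')$** is a sum $\sum_{|j|\le W}c_j\,e_n(m+j,k')$ with $|c_j|=|a_j|$. It is **standard** if $c_j=a_j$.

A **move** from $\Psi$ to $\Psi'$, of duration $T$, consists of a smooth real potential $V$ vanishing near $t=0$ and $t=T$, and a smooth function $\tilde u(t)$, $0\le t\le T$, such that:

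- $\tilde u(t)$ contains only $z$-frequencies in $[k-9,k+9]$;
- $\tilde u(t)$ and $\partial_x\tilde u(t)$ are $O(k^{-\infty})$ in $L^2(\{|x-\log\beta|\ge2\})$, uniformly in $t$.

The **error** of the move is
$$\|\tilde u(0)-\Psi\|+\|\tilde u(T)-\Psi'\|+\int_0^T\|(i\partial_t-H_0-V)\tilde u\|\,dt.$$

**Proposition 4 (transport).** Let $n\in\{0,1\}$, $|k'-k|\le1$ and $1\le\Lambda\le\sqrt k$. Suppose $\mu(m,k')$ and $\mu(m',k')$ lie in $[0.9\beta^2k,\,2.1\beta^2k]$. Then there is a move from the standard packet of type $(n,m,k')$ to some packet of type $(n,m',k')$. It has duration $\Lambda k$ and error $O(k^{-3/2})$, and $\|V\|_{C^N}\le C_N/\Lambda$ for all $N$.

*Proof.* Put $T=\Lambda k$ and
$$p(t)=(m'-m)\vartheta(t/T),\qquad\mu(t)=\mu(m,k')+\alpha p(t),\qquad v=(2n+1)\alpha.$$
Let $\eta\in(-\pi,\pi]$ represent $y-vt$. Take $U$ from Lemma 3, case (M), with $\kappa=\beta k'$ and $\theta(0)=0$. Define
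$$V=-\dot p(t)\rho(y-vt),\qquad\tilde u=e^{i(my+k'z-E_n(m,k')t+p(t)\eta)}\,U(t,x,\eta).$$
The function $\tilde u$ is smooth because $U$ vanishes for $|\eta|\ge1$. The bounds on $V$ follow from $|m'-m|\lesssim k$. The required localization follows from Lemma 3, since $|x_{\mu(t)}-\log\beta|<1$.

On the support of $\tilde u$ we have $V=-\dot p\eta$. Conjugation by the exponential turns $i\partial_t$ into
$$i\partial_t+E_n(m,k')+v(p+D_\eta)-\dot p\eta,$$
and turns $Y$ into $\mu(t)+\alpha D_\eta$. Since $\lambda_n$ is affine,
$$E_n(m,k')+v(p+D_\eta)=\kappa^2+\lambda_n(\mu(t)+\alpha D_\eta).$$
So the residual of $\tilde u$ has exactly the norm estimated in (7). Its time integral is
$$\lesssim\Lambda k\,(k^{-3}+\Lambda^{-2}k^{-5/2})\lesssim k^{-3/2}.$$

At $t=0$ and $t=T$ we have $\dot\mu=0$. The $j$th Fourier coefficient of $U$ is then $e^{i\theta}a_j$ times the degree-seven Taylor polynomial of $\phi(\mu+\nu)$, evaluated at $\nu=\alpha j$. For $|j|\le W$, this polynomial equals $f_n(\mu+\alpha j,\kappa)+O((1+j^8)\varepsilon^8)$. By (8), the terms with $|j|>W$ contribute $O(k^{-2})$. Since $p(0)=0$ and $p(T)=m'-m$, both endpoint values are within $O(k^{-2})$ of the required packets. ∎

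## 4. Changing the transverse state

When $\mu\approx q\beta^2k$, one transverse excitation has nearly the same energy as $q$ units of $z$-frequency. A weak potential can exchange the two.

**Proposition 5 (conversion).** Let $q\in\{1,2\}$, $|k'-k|\le1$, $|\mu(m,k')-q\beta^2k|\le\alpha$, and $b=3W$. Take any packet of type $(0,m,k')$ and any packet of type $(1,m+b,k'-q)$. There is a move from either one to the other with duration $\lessapprox k^{9/10}$, error $\lessapprox k^{-13/10}$, and $\|V\|_{C^N}\lessapprox k^{-2/5}$ for each $N$.

*Proof.* Fix $|j_0|\le W$. We build a pulse that exchanges $e_0(m+j_0,k')$ and $e_1(m+j_0+b,k'-q)$, and only changes the phases of the corresponding states with $j\ne j_0$. It has duration $T=k^{9/10}$ and the form
$$V=2\gamma(t)\cos(by-qz-\Omega(t)),\qquad\Omega(t)=\zeta+\omega t+\int_0^t\delta,$$
where
$$\omega=E_1(m+j_0+b,k'-q)-E_0(m+j_0,k').$$
The real functions $\gamma,\delta$ and the constant $\zeta$ are chosen below.

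**Step 1: the rotating frame.** Fix $|j|\le W$. All estimates will be uniform in $j$ and $j_0$. Put
$$m_r=m+j+rb,\quad k_r=k'-rq,\quad\mu_r=\mu(m_r,k_r),\quad\kappa_r=\beta k_r.$$
For $u=\sum_re^{-iE_0(m+j,k')t-ir\Omega(t)}\psi^{(r)}(t,x)\,e^{i(m_ry+k_rz)}$, the equation becomes
$$i\dot\psi=(L+\gamma B-\delta\mathcal N)\psi.\tag{9}$$
Here $(B\psi)^{(r)}=\psi^{(r-1)}+\psi^{(r+1)}$ and $(\mathcal N\psi)^{(r)}=r\psi^{(r)}$. In slot $r$, the operator $L$ acts as
$$h_{\mu_r,\kappa_r}+\kappa_r^2-E_0(m+j,k')-r\omega.$$
We restrict these operators to $|r|\le4$. This causes no error, because our approximate solution will occupy only the slots $-2\le r\le3$.

**Step 2: the spectrum of $L$.** Put $b'=\alpha b-\alpha'q$, so that $\mu_r=\mu_0+rb'$. By (4), for $r\ge0$,
$$E_r(m_r,k_r)-E_0(m+j,k')=r(2\mu_0-2q\beta^2k'+b'-1)+Qr^2,$$
where $Q=q^2\beta^2+2b'-1=6\alpha W+O(1)$. In particular $\omega=O(W)$.

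For $0\le r\le4$ let $F_r$ be the vector with $f_r(\mu_r,\kappa_r)$ in slot $r$ and zero elsewhere. Then
$$LF_r=\ell_rF_r,\qquad\ell_r=2\alpha(j-j_0)r+Qr(r-1)=O(W).$$
We have
$$\ell_r-\ell_{r'}=(r-r')\big(2\alpha(j-j_0)+Q(r+r'-1)\big).$$
Since $|j-j_0|\le2W$, these five eigenvalues are separated by at least $2\alpha$. The only exception is $\ell_0=\ell_1=0$ when $j=j_0$.

Let $P$ be the orthogonal projection onto the span of $F_0,\dots,F_4$. For $n\le5$, the $n$th eigenvalue of $L$ in slot $r$ is $2(n-r)q\beta^2k+O(W)$. The remaining spectrum in that slot lies higher. So the spectrum of $L$ on the range of $1-P$ is at distance $\gtrsim k$ from all the $\ell_r$.

**Step 3: the couplings.** Put $\tau_r=\langle BF_r,F_{r+1}\rangle\in\mathbb R$ for $0\le r\le3$. The centres $x_r=\log(\mu_r/\kappa_r)$ satisfy
$$d_r:=\sqrt{\mu_r}\,(x_{r+1}-x_r)\asymp Wk^{-1/2},$$
and $\mu_{r+1}/\mu_r=1+O(W/k)$. By (5),
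$$\tau_r=\langle\mathcal H_r,\mathcal H_{r+1}(\cdot-d_r)\rangle+O(k^{-1/2})=-d_r\sqrt{(r+1)/2}+O(k^{-1/2}).$$
Since $W\to\infty$, it follows that
$$|\tau_r|\asymp Wk^{-1/2},\qquad\|PBP\|\lessapprox k^{-1/2}.\tag{10}$$

Take $F_0$ or $F_1$ as the initial vector, and let $\ell$ be its eigenvalue. Let $\Pi$ be the orthogonal projection onto $\ker(L-\ell)$, and put $R=(L-\ell)^{-1}(1-\Pi)$. The operator $R$ is self-adjoint, preserves slots, and commutes with $P$. By Step 2, $\|RP\|\lesssim1$ and $\|R(1-P)\|\lesssim k^{-1}$.

Introduce the norm $|\psi|_+=\|P\psi\|+k^{1/2}\|(1-P)\psi\|$. From (10) and $\|B\|\le2$ we get
$$|R\psi|_+\lesssim|\psi|_+,\qquad\|PB\psi\|+|RB\psi|_+\lessapprox k^{-1/2}|\psi|_+.\tag{11}$$
In particular $\|\Pi BRB\Pi\|\lessapprox k^{-1}$.

**Step 4: the pulse.** Let $\tau$, $s_0$, $s_1$ be the values for $j=j_0$ of $\tau_0$, $\langle BRBF_0,F_0\rangle$, $\langle BRBF_1,F_1\rangle$. Define
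$$\gamma(t)=\frac{\pi}{2\tau T}\vartheta'(t/T),\qquad\delta=(s_0-s_1)\gamma^2.$$
Then $|\partial_t^i\gamma|\lesssim k^{1/2}T^{-1-i}$ and $|\partial_t^i\delta|\lessapprox T^{-2-i}$. Since $b,\omega=O(W)$, the stated bounds on $V$ follow.

For general $j$, let $\psi_0(t)\in\operatorname{ran}\Pi$ solve
$$i\dot\psi_0=(\gamma\Pi B-\gamma^2\Pi BRB-\delta\mathcal N)\psi_0\tag{12}$$
with the chosen initial vector. If $j\ne j_0$, then $\Pi$ has rank one, and $\psi_0$ changes only by a phase.

If $j=j_0$, the range of $\Pi$ is spanned by $F_0$ and $F_1$. The matrix $\Pi BRB\Pi$ is diagonal, because $BRB$ preserves the parity of $r$. So the generator in (12) is
$$\gamma\tau\begin{pmatrix}0&1\\1&0\end{pmatrix}-\gamma^2s_0\,\mathrm{Id}.$$
As $\int_0^T\gamma\tau\,dt=\pi/2$, the evolution exchanges $F_0$ and $F_1$ up to a phase.

**Step 5: the error.** Put
$$\psi_1=-\gamma RB\psi_0,\qquad\psi_2=R(i\dot\psi_1-\gamma B\psi_1),\qquad\psi=e^{-i\ell t}(\psi_0+\psi_1+\psi_2).$$
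Both correctors vanish near $t=0$ and $t=T$. Using (12), $(L-\ell)R=1-\Pi$ and $\Pi\psi_1=0$, we find
$$(i\partial_t-L-\gamma B+\delta\mathcal N)\psi=e^{-i\ell t}\big(i\dot\psi_2-\gamma B\psi_2+\delta\mathcal N(\psi_1+\psi_2)\big).$$
By (11) and (12), $|\partial_t^i\psi_l|_+\lessapprox T^{-l-i}$ for $l=0,1,2$. So the residual has norm $\lessapprox k^{1/2}T^{-3}$. Its time integral is $\lessapprox k^{1/2}T^{-2}=k^{-13/10}$.

**Step 6: localization.** Let $w(x)=\exp(\sqrt k\min(|x-x_0|,1))$. Suppose $(h_{\mu_r,\kappa_r}-\lambda)f=f^\sharp$ with real $\lambda=O(k)$. Integration by parts gives
$$\|(wf)'\|^2+\int\Big((\mu_r-\kappa_re^x)^2-\lambda-(w'/w)^2\Big)|wf|^2dx=\operatorname{Re}\langle wf^\sharp,wf\rangle.$$
Since $|x_r-x_0|\lesssim W/k$, the large bracket is at least $k$ outside an interval $|x-x_0|\le Ck^{-1/2}$. On that interval $w$ is bounded and the bracket is at least $-O(k)$. Hence
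$$\|(wf)'\|^2+k\|wf\|^2\lesssim\|wf^\sharp\|^2+k\|f\|^2.$$

Apply this first to the $F_r$, and then slot by slot to $\psi_1,\dot\psi_1,\psi_2$, using $(L-\ell)R=1-\Pi$. All their weighted norms are bounded by a power of $k$. So $\psi$ and $\partial_x\psi$ are $O(k^{-\infty})$ in $L^2(\{|x-x_0|\ge1\})$. This suffices, since $x_0=\log(q\beta)+o(1)$. The $z$-frequencies $k_r$ lie in $[k-9,k+9]$.

**Step 7: the phases.** Equation (9) does not involve $\zeta$. In the original frame, the amplitude from slot $r$ to slot $r'$ therefore depends on $\zeta$ only through the factor $e^{-i(r'-r)\zeta}$.

Apply the pulses $j_0=-W,\dots,W$ in succession, with constants $\zeta_{j_0}$, and superpose the approximate solutions. Each component of the packet is exchanged exactly once. The final phase of component $j$ is $\mp\zeta_j$ plus a number independent of all the $\zeta$'s. We can thus prescribe every final phase. Summing over components and pulses costs only a factor $O(W^2)$. ∎

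## 5. Proof of Theorem 1

**The metric.** Let $I=[\log\beta-3,\log\beta+3]$. We need $(M,g)$ to contain an isometric copy of $I\times\mathbb T^2\times\mathbb T^{d-3}$, with the product of $g_0$ and the flat metric.

The torus $\mathbb T^{d-1}$ embeds in any $d$-dimensional ball as a two-sided hypersurface. Put the product metric on a collar of it, and glue to the given metric by a partition of unity.

For the statement about $\mathbb T^d$, use standard coordinates $(\tilde x,y_1,y_2,\dots)$ and a large integer $J$. Set
$$z=y_1,\quad y=y_2-Jy_1,\quad\beta=(1+J^2)^{-1/2},\quad\alpha=\beta^{-1},\quad\alpha'=-J\beta.$$
Then $Y=\beta(D_{y_2}-JD_{y_1})$ and $Z=\beta(D_{y_1}+JD_{y_2})$, so $iY,iZ$ are orthonormal for the flat metric. Fix a real $A\in C^\infty(\mathbb T)$ with $A(\tilde x)=e^{\tilde x}$ for $|\tilde x|\le3$. Declare
$$\partial_{\tilde x},\quad i(Y-\beta A(\tilde x)Z),\quad iZ$$
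and the remaining coordinate fields to be orthonormal. With $x=\tilde x+\log\beta$, this is the required metric for $x\in I$. It converges in $C^\infty$ to the flat metric as $J\to\infty$.

We regard functions of $(x,y,z)$ supported over $I$ as functions on $M$. We multiply the measure on $M$ by a constant so that the norms agree.

**The cycle.** Choose integers $m_k,m_k'$ with
$$|\mu(m_k,k)-\beta^2k|\le\alpha,\qquad|\mu(m_k',k+1)-2\beta^2k|\le\alpha.$$
Given a packet $\Psi_k$ of type $(0,m_k,k)$, cycle $k$ consists of four moves, with $b=3W_k$.

1. Convert, with $q=1$ and $k'=k$, to the standard packet of type $(1,m_k+b,k-1)$.
2. Transport to a packet of type $(1,m_k'+b,k-1)$.
3. Convert, with $q=2$ and $k'=k+1$, to the standard packet of type $(0,m_k',k+1)$.
4. Transport to a packet of type $(0,m_{k+1},k+1)$.

Add the components with $W_k<|j|\le W_{k+1}$ to obtain $\Psi_{k+1}$. By (8) this costs at most $k^{-2}$. The total error of the cycle is $O(k^{-5/4})$. If both transports use the parameter $\Lambda_k\in[1,\sqrt k]$, the duration of the cycle is $\asymp\Lambda_kk$.

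Start at time $0$ from a standard packet $\Psi_{k_0}$, with $k_0$ large, and run the cycles $k\ge k_0$ in succession. Let $t_k$ be the starting time of cycle $k$.

Choose real cutoffs $\chi(x),\tilde\chi(x)$ supported in the interior of $I$, with $\chi=1$ for $|x-\log\beta|\le2$ and $\tilde\chi=1$ on $\operatorname{supp}\chi$. Multiply the potentials of the moves by $\tilde\chi$, and put $V=0$ for $t\le0$. This defines $V\in\mathcal B$. During cycle $k$,
$$\|V\|_{C^N}\le C_N(\Lambda_k^{-1}+k^{-1/3}).\tag{13}$$

**The exact solution.** Multiplying $\tilde u$ by $\chi$ adds only the commutator $[D_x^2,\chi]\tilde u=O(k^{-\infty})$ to the residual. By Duhamel's formula and unitarity, for $t_k\le t<t_{k+1}$,
$$\|\mathcal U(t,t_k)\chi\Psi_k-\chi\tilde u(t)\|+\|\mathcal U(t_{k+1},t_k)\chi\Psi_k-\chi\Psi_{k+1}\|\lesssim k^{-5/4}.$$
These errors are summable, and $\|\chi\Psi_k\|\to1$. So $u_*=\lim_k\mathcal U(0,t_k)\chi\Psi_k$ exists and has norm one. Moreover $\|\mathcal U(t,0)u_*-\chi\tilde u(t)\|\to0$. For every solution of (1) it follows that
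$$\langle u(t),\chi\tilde u(t)\rangle\to\langle u_0,u_*\rangle\qquad(t\to\infty).$$

A component $f$ of $\chi\tilde u(t)$ with $z$-frequency $l$ satisfies $f=l^{-N}(\tilde\chi D_z)^Nf$. During cycle $k$ we have $|l-k|\le9$. Hence $\|\chi\tilde u(t)\|_{H^{-s}}\lesssim k^{-s}$, first for integer $s\ge0$ and then for all $s\ge0$ by interpolation. If $\langle u_0,u_*\rangle\ne0$, duality gives
$$\|u(t)\|_{H^s}\ge c\,k^s\qquad(t_k\le t<t_{k+1},\ k\text{ large}).\tag{14}$$

**Part (a).** Take $\Lambda_k=\Lambda$ constant and $k_0\ge\Lambda^2$. By (13), $V$ lies in the given neighbourhood of $0$ if $\Lambda$ is large. Since $t_k\asymp k^2$ as $k\to\infty$, (14) is the lower bound in (3) for large $t$. On bounded time intervals that bound follows from conservation of the $L^2$ norm. The upper bound is (2).

**Part (b).** Take $\Lambda_k=\min\big(\sqrt k,\ \inf_{t\ge k}t/G(t)\big)$. This sequence is nondecreasing and tends to infinity, so $V$ decays with all derivatives by (13). During cycle $k>k_0$ we have $k\le t\lesssim\Lambda_kk^2$. Thus $k^2\gtrsim t/\Lambda_k\ge G(t)$, and (14) gives the claim. ∎

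## 6. Proof of Theorem 2

Here the packet can be pushed forever, because $x$ winds around a circle.

**The manifold.** On $\mathbb R_x\times\mathbb T^3_{y,z_1,z_2}$ consider
$$X_1=D_x,\quad X_2=D_y-2xD_{z_1}-x^2D_{z_2},\quad X_3=D_{z_1}+(x-1)D_{z_2},\quad X_4=D_{z_2}.$$
By the chain rule, these are invariant under
$$(x,y,z_1,z_2)\mapsto(x+1,\ y,\ z_1-2y,\ z_2+z_1-y).$$
Let $M$ be the quotient by this map. It is a closed manifold, a nilmanifold of the Engel group, and $y$ is a well-defined function $M\to\mathbb T$. Declare the fields $iX_j$ orthonormal. The metric is real analytic, and $-\Delta_g=\sum X_j^2$ as in Section 3. Set $V_0=-\rho(y-t)$.

On functions $f(x,y)e^{iz_2}$ on the cover, $-\Delta_g$ acts as
$$D_x^2+(D_y-x^2)^2+(x-1)^2+1=K(D_y-\tfrac12)+D_y+\tfrac74,\tag{15}$$
where $K$ is the family (E).

**The approximate solution.** For $a\in C_c^\infty(-1,1)$ and large $t$, take $U$ from Lemma 3 with $\alpha=1$ and $\mu(t)=Ft-\frac12$. Use the same $\theta$ for all $a$. Let $\eta\in(-\pi,\pi]$ represent $y-t$. Let $\chi_0\in C_c^\infty(-\frac13,\frac13)$ equal $1$ near $0$. Define
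$$\tilde u_a(t)=\chi_0\big(x-\sqrt{\mu(t)}\big)\,e^{i(z_2-7t/4+Ft\eta)}\,U(t,x,\eta).$$
Its support projects injectively to $M$, so we regard it as a function on $M$.

Conjugation by the exponential turns $i\partial_t$ into $i\partial_t+\frac74+Ft+D_\eta-F\eta$, and turns $D_y$ into $Ft+D_\eta$. By (15), it turns $i\partial_t+\Delta_g-FV_0$ into $i\partial_t-K(\mu(t)+D_\eta)$ on $|\eta|<1$. The cutoff contributes $O(t^{-\infty})$. Since $\ddot\mu=0$ and $\varepsilon\asymp t^{-1/4}$, estimate (7) gives
$$\|(i\partial_t+\Delta_g-FV_0)\tilde u_a\|=O(t^{-3/2}).$$
This is integrable, so
$$\mathcal Wa=\lim_{t\to\infty}\mathcal U(0,t)\tilde u_a(t)$$
exists. The map $\mathcal W$ is linear, and $\|\tilde u_a(t)\|\to\|a\|$ for the normalized measures. It therefore extends to an isometry $L^2(-1,1)\to L^2(M)$.

**The spectrum.** By Lemma 3, $U=e^{i\theta}\phi(\mu(t))\,a+o(1)$ in $L^2$. Also
$$\theta(t+2\pi)-\theta(t)=O(t^{-1}),\qquad\|\phi(\mu+2\pi F)-\phi(\mu)\|=O(\varepsilon).$$
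Hence $\tilde u_a(t+2\pi)=\tilde u_{Sa}(t)+o(1)$, where $S$ is multiplication by $e^{2\pi i(F\eta-7/4)}$. Periodicity gives $\mathcal U(2\pi,t+2\pi)=\mathcal U(0,t)$, and so
$$\mathcal U(2\pi,0)\,\mathcal W=\mathcal WS.$$
Since $S$ is unitary, $\operatorname{ran}\mathcal W$ reduces the monodromy. On this subspace the monodromy is unitarily equivalent to $S$, whose spectrum is absolutely continuous.

**The growth.** Suppose $u_0\in H^s$ is not orthogonal to $\operatorname{ran}\mathcal W$. Choose $a\in C_c^\infty(-1,1)$ with $\langle u_0,\mathcal Wa\rangle\ne0$. Then $\langle u(t),\tilde u_a(t)\rangle$ has a nonzero limit.

On the support of $\tilde u_a(t)$ in the cover we have $x-1\asymp\sqrt t$, and
$$\tilde u_a=X_3^N\big((x-1)^{-N}\tilde u_a\big).$$
Since $iX_3$ is a smooth vector field on $M$, interpolation gives $\|\tilde u_a(t)\|_{H^{-s}}\lesssim t^{-s/2}$. Duality gives the lower bound in (3), and (2) gives the upper bound. ∎

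## References

1. D. Bambusi, B. Grébert, A. Maspero, D. Robert, *Reducibility of the quantum harmonic oscillator in d-dimensions with polynomial time-dependent perturbation*, Anal. PDE 11 (2018).
2. D. Bambusi, B. Grébert, A. Maspero, D. Robert, *Growth of Sobolev norms for abstract linear Schrödinger equations*, J. Eur. Math. Soc. 23 (2021), 557–583.
3. D. Bambusi, B. Langella, *Growth of Sobolev norms in quasi-integrable quantum systems*, arXiv:2202.04505.
4. M. Berti, A. Maspero, *Long time dynamics of Schrödinger and wave equations on flat tori*, arXiv:1811.06714.
5. J. Bourgain, *Growth of Sobolev norms in linear Schrödinger equations with quasi-periodic potential*, Comm. Math. Phys. 204 (1999).
6. J. Bourgain, *On growth of Sobolev norms in linear Schrödinger equations with smooth time dependent potential*, J. Anal. Math. 77 (1999), 315–348.
7. A. Chabert, *Weakly turbulent solution to the Schrödinger equation on the two-dimensional torus with real potential decaying to zero at infinity*, Anal. PDE 18 (2025), 2061–2080.
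8. J.-M. Delort, *Growth of Sobolev norms of solutions of linear Schrödinger equations on some compact manifolds*, Int. Math. Res. Not. (2010).
9. J.-M. Delort, *Growth of Sobolev norms for solutions of time dependent Schrödinger operators with harmonic oscillator potential*, Comm. PDE 39 (2014).
10. S. Graffi, K. Yajima, *Absolute continuity of the Floquet spectrum for a nonlinearly forced harmonic oscillator*, arXiv:math-ph/0003007.
11. A. Hannani, V. Sohinger, G. Staffilani, *On the growth of Sobolev norms of solutions to linear Schrödinger equations with a random potential*, arXiv:2611.40025.
12. E. Haus, A. Maspero, *Long time growth of Sobolev norms in time dependent semiclassical anharmonic oscillators*, arXiv:1904.03703.
13. J. Howland, *Floquet operators with singular spectrum, I and II*, Ann. Inst. H. Poincaré Phys. Théor. (1989).
14. M. Levi, E. Zehnder, *Boundedness of solutions for quasiperiodic potentials*, SIAM J. Math. Anal. 26 (1995).
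15. A. Maspero, *Lower bounds on the growth of Sobolev norms in some linear time dependent Schrödinger equations*, arXiv:1801.06813.
16. A. Maspero, D. Robert, *On time dependent Schrödinger equations: global well-posedness and growth of Sobolev norms*, arXiv:1610.03359.
17. G. Nenciu, *Adiabatic theory: stability of systems with increasing gaps*, Ann. Inst. H. Poincaré Phys. Théor. 67 (1997).
18. L. Thomann, *Growth of Sobolev norms for linear Schrödinger operators*, arXiv:2006.02674.
19. D. Turaev, *Exponential energy growth due to slow parameter oscillations in quantum mechanical systems*, Phys. Rev. E 93 (2016).
20. L. D. Landau, E. M. Lifshitz, *Quantum Mechanics: Non-Relativistic Theory*, 3rd ed., Pergamon, 1977.
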